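# Efficient rank-based estimation of extreme-value copulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Genest and Segers (2009) asked for a semiparametrically efficient estimator of the Pickands dependence function. We construct one, in every dimension, from the ranks alone. It attains the exact local asymptotic minimax risk at every extreme-value copula, with no smoothness assumption. We also identify the tangent space of the model, under a finite Fisher information condition when the margins are unknown and under no condition when they are known.

## 1. Introduction

Let $Y_1,\dots,Y_n$ be i.i.d. in $\mathbb R^d$, with unknown continuous margins $F_1,\dots,F_d$ and an extreme-value copula
$$C(u)=\exp\{-\ell(-\log u)\},\qquad \ell(x)=E\max_j x_jW_j,\qquad W_j\ge0,\quad EW_j=1 .$$
The restriction $A$ of $\ell$ to the unit simplex $\Delta$ is the Pickands dependence function.

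**Previous results.** The classical estimators are due to Pickands [16] and to Capéraà, Fougères and Genest (CFG) [4]. For known margins, optimal endpoint corrections were found in [12, 17]. Genest and Segers [11] proved asymptotic normality of the rank-based versions for $d=2$ and smooth $A$, and Gudendorf and Segers [13] treated general $d$. Bücher, Dette and Volgushev [3] and Peng, Qian and Yang [15] introduced larger classes of estimators, which average the empirical copula along one curve, and [3] optimized the weight within its class. Likelihood theory for parametric submodels is developed in [9].

These optimality results concern restricted classes of estimators or parametric models. The paper [11] closes with: "the problem of constructing a truly semiparametric efficient estimator of a Pickands dependence function remains open." To my knowledge, neither the efficiency bound nor an estimator attaining it has been found, even for $d=2$ with known margins.

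**This paper** solves the problem for all $d$. The estimator uses all the max-stability identities as control variates. Using a growing, regularized set of moment conditions is a familiar idea [5, 6], and the same identities were used for testing in [14]. The main work is to prove that no further information can be extracted, although the margins are arbitrary and the spectral measure may be singular or vanish on open sets. This is done in Propositions 6 and 8.

## 2. Results

### Notation

Operations and inequalities on vectors are coordinatewise, and "homogeneous" means homogeneous of degree one. Let $\mathcal L$ be the set of all functions $\ell$ as above, with distance $|\ell-\ell'|_\Delta=\sup_\Delta|\ell-\ell'|$. Let $\ell_j\in[0,1]$ be the right partial derivative of $\ell$.

Call $x\in[0,\infty)^d$ a *smooth point* if the two-sided $j$th partial derivative exists at $x$ whenever $x_j>0$. The smooth points form a cone that contains almost every point of each face of the orthant. By convexity,
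$$\ell^n\to\ell,\quad x^n\to x\text{ smooth for }\ell,\quad x_j>0\quad\Longrightarrow\quad \ell^n_j(x^n)\to\ell_j(x).\tag{1}$$

Replacing each coordinate $y_j$ of an observation by $-\log F_j(y_j)$ gives a vector $X$ whose law $P$ satisfies $P(X>x)=e^{-\ell(x)}$. Let $L_0^2$ be the space of centred functions in $L^2(P)$. Write $\mathbb G_nf=n^{-1/2}\sum_if(X_i)$ for the transformed sample. Put
$$\chi_x=1-e^{\ell(x)}1\{X>x\},\qquad \psi_x=\chi_x-\sum_j\ell_j(x)\chi_{x_je_j}.$$
Then
$$\langle\chi_x,\chi_y\rangle=e^{\ell(x)+\ell(y)-\ell(x\vee y)}-1.\tag{2}$$
By (1) and (2), $\langle\psi_x,\psi_y\rangle$ is jointly continuous in $(\ell,x,y)$ wherever $x$ and $y$ are smooth. For $g\in L^2_0$ write
$$\lambda_g(x)=\langle\chi_x,g\rangle=-E[g\mid X>x],\qquad \dot\ell_g(x)=\langle\psi_x,g\rangle=\lambda_g(x)-\sum_j\ell_j(x)\lambda_g(x_je_j).$$
The function $\lambda_g$ determines $g$. Define
$$\mathcal T=\{g\in L_0^2:\ \dot\ell_g\text{ is homogeneous on the smooth points}\}.$$
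Thus $\mathcal T^\perp$ is the closed span of the contrasts $r^{-1}\psi_{rx}-\psi_x$, with $x$ smooth and $r>0$. It suffices to take $r\in\{2,3\}$, because these generate a dense multiplicative group.

Let $\psi_w^*$ be the projection of $\psi_w$ on $\mathcal T$, and put $V_\ell(w)=\|\psi_w^*\|^2$. Let $\mathbb B$ be the centred Gaussian process on $[0,1]^d$ with the covariances of the projections of the $\chi_x$ on $\mathcal T$. It has continuous paths, since $\|\chi_x-\chi_y\|^2\le C|x-y|$. The process
$$\mathbb A(w)=\mathbb B(w)-\sum_j\ell_j(w)\mathbb B(w_je_j),\qquad w\in\Delta,\tag{3}$$
has covariance $\langle\psi^*_w,\psi^*_{w'}\rangle$.

### The estimator

Let $\hat C_n$ be the empirical distribution function of the rank vectors divided by $n+1$, and put
$$\hat\ell(x)=-\log\{\hat C_n(e^{-x})\vee n^{-1}\}.$$
Choose measurably a pilot $\bar\ell\in\mathcal L$ that minimizes $|\bar\ell-\hat\ell|_\Delta$ to within $1/n$.

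Take integers $m=m_n\to\infty$ with $m=o(\log n)$, and cut $[0,m]^d$ into cubes of side $1/m$. For each cube $B$ and $r\in\{2,3\}$, set
$$Z_{r,B}=m^d\!\int_B\{r^{-1}\hat\ell(rx)-\hat\ell(x)\}\,dx,\qquad \zeta_{r,B}=m^d\!\int_B\{r^{-1}\psi_{rx}-\psi_x\}\,dx .$$
Collect these into vectors $Z$ and $\zeta$, and let $\Sigma_\ell$ be the covariance matrix of $\zeta$. By (2), $\Sigma_\ell$ and $\langle\psi_w,\zeta\rangle_\ell$ are explicit integrals involving only $\ell$ and the $\ell_j$. The estimator is
$$\hat A_n(w)=\hat\ell(w)-\langle\psi_w,\zeta\rangle_{\bar\ell}^{\top}\,(\Sigma_{\bar\ell}+m^{-1}\mathrm{Id})^{-1}Z,\tag{4}$$
truncated to $[0,2]$. It depends only on the ranks.

### Main theorems

In Theorems 1 and 3, $\ell\in\mathcal L$ is arbitrary and $\Delta_0\subset\Delta$ is a compact set of smooth points. If $d=2$ and $A$ is differentiable on $(0,1)$, one can take $\Delta_0=\Delta$.

**Theorem 1 (limit law).** For $w\in\Delta_0$,
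$$\sqrt n\{\hat A_n(w)-A(w)\}=\mathbb G_n\psi_w^*+o_P(1).$$
If $|\ell^n-\ell|_\Delta=O(n^{-1/2})$, then under $\ell^n$ and arbitrary continuous margins, $\sqrt n(\hat A_n-A^n)\rightsquigarrow\mathbb A$ in the uniform norm on $\Delta_0$.

The exponent measure $\mu$ is the image of $dr\otimes\operatorname{law}(W)$ under $(r,W)\mapsto r/W$, restricted to $(0,\infty]^d\setminus\{\infty\}^d$. It satisfies $\mu\{z\not>x\}=\ell(x)$. The following condition says that it has finite Fisher information for a change of scale in each coordinate.

**(F)** On each face $(0,\infty)^I\times\{\infty\}^{I^c}$, the measure $\mu$ has a Lebesgue density $p_I$, possibly zero. Its square root is weakly differentiable, and $\int_{z_j\le1}(z_j\partial_j\sqrt{p_I})^2\,dz_I<\infty$ for $j\in I$.

Under (F) every point is smooth, because $\mu$ does not charge ties $z_i/x_i=z_j/x_j<\infty$. By convexity of Fisher information, (F) holds if, on each event $\{\operatorname{supp}W=I\}$, the vector $\log W_I$ has a subdensity $q_I$ with
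$$\int e^{y_j}(\partial_j\sqrt{q_I})^2\,dy<\infty\qquad(j\in I).\tag{5}$$
Condition (F) covers independence and the nondegenerate logistic, asymmetric logistic, negative logistic, Dirichlet, Hüsler–Reiss and extremal-$t$ models, in all dimensions.

The *tangent space* is the closed linear span of the scores of paths in the model that are differentiable in quadratic mean (DQM).

**Theorem 2 (semiparametric efficiency).**

(a) With unknown margins and under (F), the tangent space is $\mathcal T$ and the efficient influence function of $A(w)$ is $\psi_w^*$. Hence $\hat A_n$ is regular and efficient.

(b) With known margins and for every $\ell\in\mathcal L$, the tangent space is
$$\mathcal T_0=\{g\in L_0^2:\lambda_g\text{ is homogeneous and }\lambda_g(e_j)=0\text{ for all }j\}.$$
The efficient influence function is the projection of $\chi_w$ on $\mathcal T_0$. An efficient estimator, converging weakly in the uniform norm on $\Delta$, is obtained from (4) by using the true margins in $\hat C_n$, replacing $\psi$ by $\chi$, and appending $\hat\ell(e_j)-1$ to $Z$ and $\chi_{e_j}$ to $\zeta$ for each $j$.

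The next theorem needs neither (F) nor any regularity of the competing estimators. Let $\|\cdot\|_*$ be the supremum norm on $\Delta_0$ or the norm of $L^2(\Delta)$. Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous, nondecreasing and of at most polynomial growth. For an estimator $T_n$ put
$$\mathcal R_{n,\varepsilon}(T_n)=\sup E\,\Phi(\sqrt n\,\|T_n-A'\|_*),$$
where the supremum is over all continuous margins and all $\ell'\in\mathcal L$ with $|\ell'-\ell|_\Delta<\varepsilon$.

**Theorem 3 (exact local minimax risk).** For every $d\ge2$, every $\ell\in\mathcal L$ and every sequence of estimators $T_n(Y_1,\dots,Y_n)$,
$$\lim_{\varepsilon\downarrow0}\liminf_n\mathcal R_{n,\varepsilon}(T_n)\ \ge\ E\,\Phi(\|\mathbb A\|_*)\ =\ \lim_{\varepsilon\downarrow0}\limsup_n\mathcal R_{n,\varepsilon}(\hat A_n).$$

In particular, the local minimax constant for the mean integrated squared error is $\int_\Delta V_\ell$ at every extreme-value copula, and nothing is lost by keeping only the ranks. Projecting $\hat A_n$ in $L^2(\Delta)$ on the convex set of Pickands functions, as in [13], cannot increase the $L^2$ error. So this constant is also attained by an estimator that satisfies all the shape constraints.

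The rank-based Pickands and CFG estimators have influence functions
$$\psi_w^\varpi=\int_0^\infty r^{-1}\psi_{rw}\,\varpi(r)\,dr,$$
with the probability densities $\varpi(r)=A(w)^2re^{-rA(w)}$ and $\varpi(r)=A(w)e^{-rA(w)}$ respectively [11, 13]. The estimators of [3] correspond to other $\varpi$.

**Corollary 4.** Let $w$ be a smooth point.

(a) For all these estimators, $V_\ell(w)\le\|\psi^\varpi_w\|^2$. For the CFG estimator the inequality is strict unless its variance is zero.

(b) At independence, $V_\ell\equiv0$. If $w$ is not a vertex, the asymptotic efficiencies of the Pickands and CFG estimators tend to zero as $\ell$ tends to independence.

All the results are asymptotic; finite-sample tuning of (4) is not studied here.

## 3. Proof of Theorem 1 and of the upper bound in Theorem 3

The error bounds in Steps 1–3 are uniform in the true $\ell$. Note that $e^{Cm}=n^{o(1)}$ for every constant $C$.

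**Step 1: linearization.** Let $S_n(x)=n^{-1}\#\{i:X_i>x\}$ and $\alpha_n=\sqrt n(S_n-e^{-\ell})$. Apply Bernstein's inequality on the grid $e^{-x_j}\in\{0,1/n,\dots,1\}$ and use monotonicity. This gives an event $\Omega_n$, of probability $1-O(n^{-q})$ for every $q$, on which $\sup|\alpha_n|\le\log n$ and
$$|\alpha_n(x)-\alpha_n(y)|\le n^{-1/5}\quad\text{whenever }\max_j|e^{-x_j}-e^{-y_j}|\le n^{-9/20}.$$
We have $\hat C_n(e^{-x})=S_n(\hat x)$, where $\hat x_j$ is an empirical quantile with $|S_n(\hat x_je_j)-e^{-x_j}|\le1/n$. Taking logarithms gives, on $\Omega_n$ and uniformly on $[0,3m]^d$,
$$\sqrt n(\hat x_j-x_j)=-\mathbb G_n\chi_{x_je_j}+O(n^{-1/6}),\qquad \sqrt n\{\hat\ell(x)-\ell(\hat x)\}=\mathbb G_n\chi_x+O(n^{-1/6}).\tag{6}$$

Put $h=d\sup_{x,j}|\hat x_j-x_j|\le n^{-1/2+o(1)}$, and extend $\ell$ to $\mathbb R^d$ by $\ell(x\vee0)$. By convexity, for almost every $x$,
$$0\le\ell(\hat x)-\ell(x)-\sum_j\ell_j(x)(\hat x_j-x_j)\le\sum_j\{\ell(x+he_j)+\ell(x-he_j)-2\ell(x)\}.$$
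The second difference of a 1-Lipschitz function has integral at most $2h^2$ over any interval. So the average of the right side over a cube is at most $2dmh^2$. Consequently, on $\Omega_n$,
$$|\sqrt nZ-\mathbb G_n\zeta|\le n^{-1/6+o(1)},\qquad|\mathbb G_n\zeta|\le n^{o(1)}.\tag{7}$$

**Step 2: the estimated coefficients.** For $t>0$, convexity gives
$$0\le t^{-1}\{\ell(x+te_j)-\ell(x)\}-\ell_j(x)\le\ell_j(x+te_j)-\ell_j(x).$$
The last expression has integral at most $t$ in $x_j$. Taking $t=|\ell-\ell'|_\Delta^{1/2}$ yields
$$\int_{[0,3m]^d}|\ell_j-\ell_j'|\le Cm^{d+1}|\ell-\ell'|_\Delta^{1/2}.$$
By (2), all inner products among the $\zeta_{r,B}$ and the $\chi_x$, $x\in[0,1]^d$, are bounded by $e^{Cm}$. When $\ell$ is replaced by $\ell'$, they change by at most
$$e^{Cm}|\ell-\ell'|_\Delta^{1/2}.\tag{8}$$
The same bounds hold for $(\Sigma_\ell+m^{-1}\mathrm{Id})^{-1}$, whose norm is at most $m$.

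Let $Rf=\langle f,\zeta\rangle^\top(\Sigma_\ell+m^{-1}\mathrm{Id})^{-1}\zeta$ be the ridge regression of $f$ on $\zeta$. Then
$$\|Rf\|\le\|f\|,\qquad\|Rf\|_\infty\le n^{o(1)}\|f\|,\qquad\|f-Rf\|^2\le\min_a\{\|f-a^\top\zeta\|^2+|a|^2/m\}.\tag{9}$$

On $\Omega_n$ we have $|\bar\ell-\ell|_\Delta\le Cn^{-1/2}\log n$. Changing one coordinate at a time, write $\ell(\hat w)-\ell(w)=\sum_j\tilde\ell_j(w)(\hat w_j-w_j)$. Here $\tilde\ell_j(w)$ is an average of $\ell_j$ over points within $o(1)$ of $w$. By (6)–(8), the truncation in (4) is inactive on $\Omega_n$ for large $n$, and uniformly on $\Delta$,
$$\sqrt n(\hat A_n-A)(w)=\mathbb G_n(\chi_w-R\chi_w)-\sum_j\big\{\tilde\ell_j(w)\,\mathbb G_n\chi_{w_je_j}-\bar\ell_j(w)\,\mathbb G_nR\chi_{w_je_j}\big\}+o(1).\tag{10}$$

**Step 3: tightness.** The processes $\mathbb G_n\chi_x$ and $\mathbb G_nR\chi_x$ on $[0,1]^d$ vanish at $0$. They are asymptotically equicontinuous, and their suprema have bounded moments of all orders, uniformly in $\ell$. For the first process this holds because orthants form a VC class. For the second, Rosenthal's inequality and (9) give
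$$E|\mathbb G_nR(\chi_x-\chi_y)|^q\le C_q|x-y|^{q/2}\qquad(q>2),$$
so Kolmogorov's criterion applies. By (10) and the truncation, $\sqrt n\sup_\Delta|\hat A_n-A|$ has bounded moments of all orders.

Now let the true parameter be $\ell^n\to\ell$. By Lindeberg's theorem, every subsequence has a further subsequence along which $\mathbb G_n(\chi_x-R\chi_x)$ converges, together with its covariances, to a continuous centred Gaussian process $\mathbb B'$. Define $\mathbb A'$ from $\mathbb B'$ by (3).

By (1), on $\Omega_n$ both $\tilde\ell_j$ and $\bar\ell_j$ tend to $\ell_j$, uniformly on $\Delta_0\cap\{w_j\ge t\}$ for each $t>0$, and almost everywhere on $\Delta$. Where $w_j<t$, the $j$th term in (10) is small by equicontinuity, as in [18]. Hence $\sqrt n(\hat A_n-A^n)\rightsquigarrow\mathbb A'$, both uniformly on $\Delta_0$ and in $L^2(\Delta)$.

**Step 4: the covariance.** Take a finite combination $\sum_ic_i\psi_{w_i}$ at smooth points. Take also a finite combination of contrasts $r^{-1}\psi_{rx}-\psi_x$, with $x$ smooth and $r\in\{2,3\}$. In the last inequality of (9), replace each contrast by $\zeta_{r,B}$ for a cube $B$ containing $x$. The coefficients stay bounded, and the inner products converge by joint continuity. Taking the infimum over combinations of contrasts gives
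$$\limsup_n\Big\|(1-R)\sum_ic_i\psi_{w_i}\Big\|_{\ell^n}\le\Big\|\sum_ic_i\psi^*_{w_i}\Big\|_\ell.\tag{11}$$
So on smooth points the covariance of $\mathbb A'$ is dominated by that of $\mathbb A$. Anderson's inequality and uniform integrability give
$$\limsup_nE\,\Phi(\sqrt n\|\hat A_n-A^n\|_*)\le E\,\Phi(\|\mathbb A\|_*).$$
As $\ell^n\to\ell$ was arbitrary, this is the upper bound in Theorem 3.

If $\ell^n=\ell$, then $(1-R)\psi_w-\psi_w^*\in\mathcal T^\perp$. So (11) and Pythagoras' theorem give $(1-R)\psi_w\to\psi_w^*$ in $L^2$. With (10), this proves the expansion in Theorem 1 and shows that $\mathbb A'$ has the law of $\mathbb A$. If $|\ell^n-\ell|_\Delta=O(n^{-1/2})$, then by (8) the covariances of the $(1-R)\chi_x$ differ by $o(1)$ from those under $\ell$. The limit is therefore the same. ∎

## 4. Information and min-convolution

In this section $\ell(e_j)$ may be any positive number. The vector $X$ is the coordinatewise minimum of a Poisson process $\Pi$ with intensity $\mu$, and $\mu(r\,\cdot)=r\mu$.

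If $X^1,X^2$ are independent with law $P$ and $0<s<1$, then $X=(X^1/s)\wedge(X^2/(1-s))$ has law $P$. Independence gives, for $g\in L_0^2$,
$$g_s:=s^{-1}E[g(X^1)\mid X]\quad\Longrightarrow\quad\lambda_{g_s}(x)=s^{-1}\lambda_g(sx).\tag{12}$$
This construction also underlies the Mehler semigroup of [7].

For a finite signed measure $\alpha$ and a positive measure $\rho$, put $\|\alpha\|_\rho^2=\int(d\alpha/d\rho)^2d\rho$, or $\infty$ if $\alpha\not\ll\rho$. For a sub-Markov kernel $\mathsf K$, Jensen's inequality gives
$$\mathsf K\rho\le c\rho'\quad\Longrightarrow\quad\|\mathsf K\alpha\|_{\rho'}^2\le c\|\alpha\|_\rho^2.\tag{13}$$

Fix a box $B=(u,v]$ with $0\le u<v<\infty$. A finite signed measure on $B$ is determined by the function $\bar\alpha(x)=\alpha\{y>x\}$ on $[u,v)$. Let $\alpha*\alpha'$ be the image of $\alpha\otimes\alpha'$ under the coordinatewise minimum. Then $\overline{\alpha*\alpha'}=\bar\alpha\,\bar\alpha'$, and the unit for $*$ is $\delta_v$. Write $e^\alpha=\sum_{k\ge0}\alpha^{*k}/k!$.

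For a measure $\alpha$ on $(0,\infty]^d$, let $\alpha^B$ be the image of its restriction to $\{z>u\}$ under $z\mapsto z\wedge v$. The *box measure* $\nu$ of $\ell$ is $\mu^B$ with its atom at $v$ removed. Since $\bar\nu(x)=\ell(v)-\ell(x)$, its mass is $|\nu|=\ell(v)-\ell(u)$, and
$$P^B=e^{-\ell(v)}\rho,\qquad\rho:=e^\nu.$$

**Lemma 5.** Put $\Gamma=2^de^{3|\nu|}$.

(a) $\rho\le e^{|\nu|}\sum_{k\le d}\nu^{*k}$ and $\rho*\rho\le2^de^{2|\nu|}\rho$.

(b) For every finite signed measure $\sigma$ on $B$, the quantities $\|\sigma*P^B\|^2_{P^B}$ and $e^{-\ell(v)}\|\sigma\|_\rho^2$ are within a factor $\Gamma$ of each other.

(c) For $g\in L_0^2$ there is a finite signed measure $\sigma$ with $\bar\sigma=-\lambda_g$ and $\sigma*P^B=(gP)^B$.

*Proof.* The minimum of $k\ge d$ points is the minimum of some $d$ of them. Hence $\nu^{*k}\le\binom kd|\nu|^{k-d}\nu^{*d}$. Summing the series for $e^\nu$ and $e^{2\nu}$ gives (a).

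The variation measure of $\alpha*e^{\pm\nu}$ is at most $|\alpha|*\rho$. So (a) and (13) give $\|\alpha*e^{\pm\nu}\|_\rho^2\le\Gamma\|\alpha\|_\rho^2$, which implies (b). For (c), take $\sigma=e^{\ell(v)}(gP)^B*e^{-\nu}$. ∎

## 5. The tangent space

We construct paths on the scale of $X$. The maps $x_j\mapsto F_j^{\leftarrow}(e^{-x_j})$ carry them to any given margins. We use the standard fact that a statistic of a DQM experiment is DQM, with score the conditional expectation of the original score [2, Appendix A.5].

### Perturbing the spectral measure

Write $z=r\theta$ with $r=\min_jz_j$. Then $\mu=c\,dr\,\Lambda(d\theta)$, where $c=\ell(\mathbf 1)\in[1,d]$ and $\Lambda$ is a probability measure. For a bounded function $h(\theta)$, consider the path $(1+th)\mu$ and put $L_h(x)=\int_{z\not>x}h\,d\mu$.

Almost surely at most $d$ points of $\Pi$ supply a coordinate of $X$. These are the extremal points of [10]. By the Mecke formula, the likelihood ratio of the set of extremal points along the path is
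$$e^{-tL_h(X)}\prod_{z\text{ extremal}}\{1+th(z)\}.$$
Since $|L_h(X)|\le\|h\|_\infty\sum_jX_j$, this family is DQM. Hence so is the law of $X$. Its score $g_h$ satisfies $\lambda_{g_h}=L_h$.

**Proposition 6.** For every $\ell\in\mathcal L$, the scores $g_h$ are dense in
$$\mathcal H=\{g\in L_0^2:\lambda_g\text{ is homogeneous}\}.$$

*Proof.* Constants depend only on $d$.

**Step 1: censoring at $\mathbf 1$ keeps a fixed fraction of the information.** Let $g\in\mathcal H$ and $J(a)=\|E[g\mid X\wedge a\mathbf 1]\|^2$. Write $X=2(X^1\wedge X^2)$. By (12),
$$g(X)=2E[g(X^1)\mid X]=E[g(X^1)+g(X^2)\mid X].$$
As $X\wedge2a\mathbf 1$ is a function of $X^1\wedge a\mathbf 1$ and $X^2\wedge a\mathbf 1$, we get $J(2a)\le2J(a)$. Since $J$ is nondecreasing, $J(a)\le(1+2a)J(1)$.

Also, $X$ is a function of $X^2$ and $X^1\wedge M\mathbf 1$, where $M=\max_jX_j^2$. Therefore
$$\|g\|^2\le4EJ(M)\le4(1+2d)J(1).\tag{14}$$

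**Step 2: disintegration.** Let $\sigma$ be the measure of Lemma 5(c) on $B=(0,\mathbf 1]$. For $0<r<1$, put $\pi_r\theta=\theta\wedge r^{-1}\mathbf 1$, and let $Q_r$ be the law of $\pi_r(X/r)$ given $\min_jX_j=r$. In the coordinates $(r,\theta)$ on $B\setminus\{\mathbf 1\}$,
$$P^B=ce^{-cr}dr\,Q_r(d\theta),\qquad\sigma=c\,dr\,\sigma_r(d\theta).$$
By Lemma 5(b), $N(r):=\|\sigma_r\|_{Q_r}^2$ is integrable on $(0,1)$.

Homogeneity of $\bar\sigma$ says that $y\mapsto(y/a)\wedge\mathbf 1$ maps $\sigma$ to $a\sigma$, for each $a\in(0,1)$. Thus $\pi_r\sigma_{ar}=\sigma_r$ for almost every $r$. By Fubini's theorem, for almost every $s$,
$$\pi_r\sigma_s=\sigma_r\quad\text{for almost every }r\in(s,1).\tag{15}$$

The slices belonging to $g_h$ are $\pi_r(h\Lambda)$. The measures in Lemma 5(c) have total mass zero here, so their atoms at $\mathbf 1$ are controlled by their slices. Applying (14) and Lemma 5(b) to $g-g_h$ gives
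$$\|g-g_h\|^2\le CD(h),\qquad D(h):=\int_0^1\|\sigma_r-\pi_r(h\Lambda)\|^2_{Q_r}\,dr.$$

Given $\min_jX_j=r$, the vector $X/r$ is distributed as $\theta\wedge\min\Pi_r$. Here $\theta\sim\Lambda$, and $\Pi_r$ is an independent Poisson process with intensity $r\mu$ on $\{\min_jz_j>1\}$. After $\pi_r$ is applied, only the points in
$$G_r=\{1<\min_jz_j<1/r\}$$
matter, and $r\mu(G_r)\le c$. Hence $\pi_r\Lambda\le e^cQ_r$, and (13) gives
$$\|\pi_r(h\Lambda)\|_{Q_r}^2\le e^c\|h\|^2_{L^2(\Lambda)}.\tag{16}$$
So $D$ is continuous on $L^2(\Lambda)$. It suffices to show that its infimum there is zero.

**Step 3: conditioning on the first Poisson point.** Fix $s$ satisfying (15) with $N(s)<\infty$. Put
$$\xi=\pi_s(\theta\wedge\min\Pi_s),\qquad U=\frac{d\sigma_s}{dQ_s}(\xi),\qquad h(\theta)=E[U\mid\theta].$$
Then $\|h\|^2_{L^2(\Lambda)}\le EU^2=N(s)$.

For $r>s$, let $E_r$ be the event that $\Pi_s$ has a point in $G_r$. Outside $E_r$ we have $\pi_r\xi=\pi_r\theta$. By (15), for almost every $r>s$,
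$$\sigma_r-\pi_r(h\Lambda)=E\big[U\,1_{E_r}(\delta_{\pi_r\xi}-\delta_{\pi_r\theta})\big].$$
On configurations with $k$ points in $G_r$, the likelihood ratio of $\Pi_s|_{G_r}$ to $\Pi_r|_{G_r}$ is at most $e^c(s/r)^k$. So the law of $\pi_r\xi$ restricted to $E_r$ is at most $C(s/r)Q_r$. The same holds for $\pi_r\theta$, because $E_r$ is independent of $\theta$ and has probability at most $cs/r$. By (13),
$$\|\sigma_r-\pi_r(h\Lambda)\|_{Q_r}^2\le C(s/r)N(s).$$
Using (16) for $r<s$, we obtain
$$D(h)\le C\,s\log(e/s)\,N(s)+2\int_0^sN(r)\,dr.$$
The function $N$ is integrable at $0$, whereas $1/\{s\log(e/s)\}$ is not. So the right side tends to zero along a sequence of admissible $s\downarrow0$. ∎

### Perturbing the margins

Let $\mathcal W$ be the space of locally absolutely continuous functions $b$ on $(0,\infty)$ with
$$\|b\|_{\mathcal W}^2=\int_0^\infty\{b'(x)^2+(1+x^{-2})b(x)^2\}e^{-x}dx<\infty,$$
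and set $b(0)=0$. Cutoff and mollification show that $C_c^\infty(0,\infty)$ is dense in $\mathcal W$.

For $g\in L_0^2$, the function $b(x)=\lambda_g(xe_j)$ belongs to $\mathcal W$. Indeed, with $g^j(y)=E[g\mid X_j=y]$,
$$b(x)=-e^x\int_x^\infty g^j(y)e^{-y}dy=e^x\int_0^xg^j(y)e^{-y}dy,\qquad b'=b+g^j.$$
Young's inequality applied to the first formula bounds $\int b^2e^{-x}$. Hardy's inequality applied to the second bounds $\int_0^1b^2/x^2$.

**Lemma 7.** Assume (F). For $b\in C_c^\infty(0,\infty)$, the path with survival functions $\exp\{-\ell(x+tb(x_j)e_j)\}$ is DQM. Its score $g_{j,b}$ satisfies
$$\lambda_{g_{j,b}}(x)=\ell_j(x)b(x_j),\qquad\|g_{j,b}\|\le C\|b\|_{\mathcal W}.$$

*Proof.* Let $b$ be supported in $(u,v)$. The path changes $\mu$ only on the strip $u<z_j<v$, which has finite mass. The new densities are $p_I(z+tb(z_j)e_j)\{1+tb'(z_j)\}$. By (F), their square roots are differentiable in $L^2$ at $t=0$. So $\Pi$ is DQM, with score $\int f\,d(\Pi-\mu)$, where
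$$f=b'(z_j)+b(z_j)\,\partial_j\log p_I.$$
Homogeneity and (F) give $\int f^2d\mu\le C\int(b'^2+b^2/x^2)\,dx$. Differentiating the survival function gives the formula for $\lambda_{g_{j,b}}$.

The law of $X$ changes only on $\{u<X_j<v\}$, so $g_{j,b}$ vanishes elsewhere. The event $\{X_j>u\}$ is independent of the points in the strip. Hence $\|g_{j,b}\|^2\le e^{-u}\int f^2d\mu$.

Now split a general $b$ by a partition of unity, with uniformly bounded derivatives, subordinate to the intervals $(k-1,k+1)$. The supports of the resulting scores overlap at most twice. Summing the bounds proves the claim. ∎

### Proof of Theorem 2

Take any DQM path in the model, with score $g$ and parameters $\ell^t$. Put $b_j(x)=\lambda_g(xe_j)$. Expanding the joint and marginal distribution functions in Sklar's identity gives, locally uniformly,
$$\ell^t\big((x_j+tb_j(x_j))_j\big)=\ell(x)+t\lambda_g(x)+o(t).$$
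Thus $|\ell^t-\ell|_\Delta=O(t)$. By (1), $(\ell^t-\ell)/t\to\dot\ell_g$ at smooth points. Hence $g\in\mathcal T$, and the derivative of $A(w)$ along the path is $\langle\psi_w,g\rangle=\langle\psi_w^*,g\rangle$.

Conversely, assume (F). For bounded $h$ and $b_j\in C_c^\infty$, the survival functions
$$\exp\big\{-(\ell+tL_h)\big((x_j+tb_j(x_j))_j\big)\big\}$$
define a path in the model. Its root densities are obtained from those of the path $(1+th)\mu$ by changes of variables, which act as unitary operators, strongly continuous in $t$. So the path is DQM with score $g_h+\sum_jg_{j,b_j}$. These scores form a linear space $\mathcal S$.

Let $g\in\mathcal T$ and $b_j(x)=\lambda_g(xe_j)$. By Lemma 7 and density, the closure of $\mathcal S$ contains functions $g_{j,b_j}$ with $\lambda_{g_{j,b_j}}(x)=\ell_j(x)b_j(x_j)$. The difference $g-\sum_jg_{j,b_j}$ has $\lambda$-function $\dot\ell_g$, so it belongs to $\mathcal H$. By Proposition 6, $\mathcal S$ is dense in $\mathcal T$.

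By Theorem 1, $\hat A_n$ is regular and asymptotically linear with the efficient influence function. It is therefore efficient [20, §25.3]. This proves (a).

With known margins, all $b_j$ vanish, so every score belongs to $\mathcal T_0$. The space $\mathcal T_0$ is closed and has finite codimension in $\mathcal H$. By Proposition 6, the scores $g_h$ that lie in $\mathcal T_0$ are dense in it, and their paths preserve the margins. Finally, $\mathcal T_0^\perp$ is the closed span of the $r^{-1}\chi_{rx}-\chi_x$ and the $\chi_{e_j}$. Section 3 applies with $\hat x=x$ and without the terms containing $\ell_j$, so no smoothness is needed. This proves (b). ∎

## 6. Removing condition (F)

At a singular copula, perturbing one margin may carry infinite information, so the preceding proof does not apply. Instead we approximate $\ell$ by parameters that satisfy (F) and are at least as hard to estimate.

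Fix a probability density $\phi$ supported in $[1,2]$ whose square root is smooth. For $\gamma,\tau\in(0,1/2)$, let $a_j=\tau^{\xi_j}$, with $\xi_1,\dots,\xi_d$ i.i.d. from $\phi$. Then $0<a_j\le\tau$, and the density $\eta$ of $a_j$ satisfies
$$E\Big(1+\frac{a_j\eta'(a_j)}{\eta(a_j)}\Big)^2=\frac1{\log^2\tau}\int\frac{\phi'^2}{\phi}.\tag{17}$$
Thus $a_j$ carries almost no information about its own scale.

For nonempty $I\subseteq[d]=\{1,\dots,d\}$, let $x_I$ be $x$ with the coordinates outside $I$ set to zero. Define
$$\mathsf S_If(x)=Ef((xe^{-a})_I),\qquad\mathsf S=\mathsf S_{[d]}+\sum_I\gamma^{|I|}\mathsf S_I,\qquad\ell'=\mathsf S\ell.$$
The number $c_0=\ell'(e_j)$ does not depend on $j$, and $\ell^{\gamma,\tau}:=\ell'/c_0$ belongs to $\mathcal L$. It has a generator $W'e^{-a}$ with $W'$ independent of $a$. So it satisfies (5), and hence (F). As $\gamma,\tau\to0$, we have $c_0\to1$ and $\ell^{\gamma,\tau}\to\ell$.

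For a finite signed measure $\omega$ on the smooth points of $\Delta$, put
$$V_\ell(\omega)=\Big\|\int\psi_w^*\,\omega(dw)\Big\|^2=\sup_{g\in\mathcal T,\ \|g\|\le1}\Big(\int\dot\ell_g\,d\omega\Big)^2.$$

**Proposition 8.** For every $\ell\in\mathcal L$ and every such $\omega$,
$$\liminf_{\gamma\to0}\ \liminf_{\tau\to0}V_{\ell^{\gamma,\tau}}(\omega)\ge V_\ell(\omega).$$

*Proof.* **Step 1: reduction.** Let $g\in\mathcal T$. The function $g_s$ of (12) has the same $\dot\ell_g$ at smooth points, and $\|g_s\|\le\|g\|/s$. Since $X_j>t$ implies $X_j^2>(1-s)t$,
$$E[g_s^2;X_j>t]\le s^{-2}\|g\|^2e^{-(1-s)t}.$$
Replace $g$ by the average of $g_s$ against a smooth density with compact support in $(s_0,1)$. This costs a factor of at most $1/s_0$ in norm, and $s_0$ can be arbitrarily close to $1$.

For the new $g$, write $\lambda=\lambda_g$, $b_j(t)=\lambda(te_j)$ and $\beta_j(y)=e^{-y}b_j(e^y)$. There is $\kappa\in(0,1)$ such that
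$$E[g^2;X_j>t]\le Ce^{-\kappa t},\tag{18}$$
and such that $M_j(t):=\sup_{0\le y\le\kappa}(|\beta_j'|+|\beta_j''|)(\log t+y)$ satisfies
$$\int_0^1M_j(t)^2\,dt<\infty,\qquad M_j(t)\le Ce^{(1-\kappa)t/2}\quad(t\ge1).\tag{19}$$
To see (19), note that the new $\beta_j$ is a smooth average of the translates $\beta_j^{\rm old}(\cdot+\log s)$, with $s$ bounded away from $1$. The old $b_j$ belongs to $\mathcal W$ and is $O(e^{t/2})$ by the Cauchy–Schwarz inequality.

Let $P'$ have survival function $e^{-\ell'}$. We shall construct $g'\in L_0^2(P')$ whose $\lambda$-function under $P'$ is
$$\lambda'(x)=\mathsf S\dot\ell_g(x)+\sum_j\ell_j'(x)b_j(x_j),$$
and which satisfies
$$\limsup_{\tau\to0}\|g'\|\le\|g\|+C\sqrt\gamma.\tag{20}$$
Here and below, $C$ may depend on $g$ and $d$, but not on $\gamma$ or $\tau$.

This suffices. The function $\mathsf S\dot\ell_g$ is homogeneous, because $(xe^{-a})_I$ is almost surely a smooth point, and it vanishes on the axes. After rescaling to unit exponential margins, $g'$ therefore belongs to the space $\mathcal T$ of $\ell^{\gamma,\tau}$, with $\dot\ell_{g'}=\mathsf S\dot\ell_g/c_0$. This tends boundedly to $\dot\ell_g$ at the smooth points of $\Delta$. The variational formula for $V$ then gives the proposition.

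To construct $g'$, put $\ell^\gamma(x)=\ell(x)+\sum_I\gamma^{|I|}\ell(x_I)$. Then $\lambda'=\mathsf S\lambda+\sum_jD_j$, where
$$D_j(x)=E\big[\ell_j^\gamma(xe^{-a})\{e^{-a_j}b_j(x_j)-b_j(x_je^{-a_j})\}\big].$$
We realize each term as a $\lambda$-function.

**Step 2: the terms $D_j$ are negligible.** These are commutators of the kind studied by DiPerna and Lions [8]. Choosing the mollifier to make a commutator small is in the spirit of Ambrosio [1].

Let $\mu^\gamma$ be the exponent measure of $\ell^\gamma$. Let $\Pi'$ be a Poisson process of pairs $(z,a)$ with intensity $\tilde\mu=\mu^\gamma\otimes\eta^{\otimes d}$. Then $X'=\min ze^a$ has law $P'$. With $y=\log z_j$, put
$$f(z,a)=\frac{\partial_{a_j}\big[\{\beta_j(y+a_j)-\beta_j(y)\}\eta(a_j)\big]}{\eta(a_j)}.$$
By Taylor's theorem, for $\tau\le\kappa/2$,
$$|f|\le M_j(z_j)\{\tau+|1+a_j\eta'(a_j)/\eta(a_j)|\}.$$
For integers $k\ge0$, let
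$$f_k=f\,1\{k<z_j\le k+1\},\qquad g^{(k)}=E\Big[\int f_k\,d(\Pi'-\tilde\mu)\,\Big|\,X'\Big].$$
Conditioning on $X'>x$ removes the points with $ze^a\not>x$. Hence $\lambda_{g^{(k)}}(x)=\int_{ze^a\not>x}f_k\,d\tilde\mu$.

Integrate first in $a_j$. The result is zero if $z_ie^{a_i}\le x_i$ for some $i\ne j$. Otherwise it is
$$\{\beta_j(\log x_j)-\beta_j(y)\}\,\eta(\log x_j-y)\,1\{k<z_j\le k+1\}.$$
On the set where $z_i>x_ie^{-a_i}$ for all $i\ne j$, the $z_j$-marginal of $\mu^\gamma$ has density $\ell^\gamma_j$, evaluated at $z_j$ and $(x_ie^{-a_i})_{i\ne j}$. Substituting $z_j=x_je^{-a_j}$ gives $\sum_k\lambda_{g^{(k)}}=D_j$.

The same calculation shows that $\lambda_{g^{(k)}}(x)=0$ when $x_j\le k$. Hence $g^{(k)}=0$ on $\{X_j'\le k\}$. The event $\{X'_j>k\}$ is independent of the points with $z_j>k$, and has probability at most $e^{-(1-\tau)k}$. So
$$\|g^{(k)}\|^2\le e^{-(1-\tau)k}\int f_k^2\,d\tilde\mu.$$
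By (17) and (19), $\sum_k\|g^{(k)}\|\le C/|\log\tau|$. Thus $D_j$ is the $\lambda$-function of an element of $L_0^2(P')$ whose norm tends to zero.

**Step 3: $\mathsf S_I\lambda$ is the $\lambda$-function of some $g_I$ with $\|g_I\|^2\le C\gamma^{-|I|}$.** Fix a small $\varepsilon>0$, to be chosen below, and let $\tau\le\varepsilon$. For $u\in\mathbb N_0^d$ put $v=u+\mathbf 1$, $B=(u,v]$ and $|u|=\max_ju_j$. Write $\lesssim$ for an inequality up to a factor $Ce^{C_d\varepsilon|u|}$, where $C_d$ depends only on $d$.

Let $\nu'$ be the box measure of $\ell'$ on $B$. Its mass is bounded in terms of $d$. For nonempty $J\subseteq[d]$, let $\nu_J$ be the box measure of the $J$-margin of $\ell$ on the enlarged box
$$B_J=\prod_{j\in J}((1-\varepsilon)u_j,v_j].$$
Then $|\nu_J|\le d(1+\varepsilon|u|)$. Define a sub-Markov kernel $\mathsf K_J$ from $B_J$ to $B$ as follows. Replace $y_j$ by $(y_je^{a_j})\wedge v_j$ for $j\in J$, set the other coordinates equal to those of $v$, and discard the result if it is not in $B$.

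Apply Lemma 5 on $B_I$ to the conditional expectation of $g$ given the coordinates in $I$. With (18), this gives a measure $\sigma_I$ satisfying
$$\overline{\mathsf K_I\sigma_I}=-\mathsf S_I\lambda\ \text{ on }[u,v),\qquad\|\sigma_I\|^2_{e^{\nu_I}}\lesssim e^{\ell(u_I)-\kappa|u_I|}.$$
We claim that
$$\mathsf K_Ie^{\nu_I}\lesssim\gamma^{-|I|}e^{\nu'}.\tag{21}$$

By Lemma 5(a), it is enough to bound $\mathsf K_I\nu_I^{*k}$ for $k\le d$. Given $k$ points, assign each coordinate at which their minimum is below $v_j$ to a point attaining that minimum. This produces disjoint sets $J_1,\dots,J_k\subseteq I$. The $J$-marginal of $\nu_I$, restricted to the set where all coordinates in $J$ are below those of $v$, is at most $\nu_J$. The kernel acts independently on the coordinates. Therefore
$$\mathsf K_I\nu_I^{*k}\le\sum_{J_1,\dots,J_k}(\mathsf K_{J_1}\nu_{J_1})*\cdots*(\mathsf K_{J_k}\nu_{J_k}),$$
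where an empty set contributes the factor $|\nu_I|\delta_v$. Since $\ell'$ contains the summand $\gamma^{|J|}\mathsf S_J\ell$,
$$\mathsf K_J\nu_J\le\gamma^{-|J|}\nu'+|\nu_J|\delta_v.$$
Now $\sum_i|J_i|\le|I|$ and $(\delta_v+\nu')^{*k}\le k!\,e^{\nu'}$, which proves (21).

On the interior of $B$, define $g_I$ as the density of $(\mathsf K_I\sigma_I)*P'^B$ with respect to $P'^B$. By (13), (21), Lemma 5(b) and $\ell'\ge(1-\varepsilon)\ell$,
$$\int_Bg_I^2\,dP'\lesssim\gamma^{-|I|}e^{-\ell(u)+\ell(u_I)-\kappa|u_I|}\le\gamma^{-|I|}e^{-\kappa|u|/(2d)}.\tag{22}$$
For the last inequality, either $|u_I|\ge|u|/(2d)$, or else $\ell(u)-\ell(u_I)\ge|u|/2$. Choose $\varepsilon<1/4$ with $C_d\varepsilon<\kappa/(4d)$. Summing over $u$ gives the required norm bound.

The continuous function $-e^{-\ell'}\mathsf S_I\lambda$ has the same rectangle increments as the survival function of $g_IP'$ inside each cell, and hence on all bounded rectangles. It tends to zero at infinity, since $|\mathsf S_I\lambda|\le\|g\|e^{\ell/2}$. So the two functions coincide. In particular $g_I$ is centred and $\lambda_{g_I}=\mathsf S_I\lambda$.

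It follows that $\|\sum_I\gamma^{|I|}g_I\|\le C\sqrt\gamma$. To prove (20), it remains to bound the leading term sharply.

**Step 4: for fixed $\gamma$, $\limsup_{\tau\to0}\|g_{[d]}\|\le\|g\|$.** First, $g_{[d]}^2$ is uniformly integrable under $P'$ as $\tau\to0$. By (22), it suffices to check this on one cell. There, split $\sigma_{[d]}$, which does not depend on $\tau$, into a part with bounded density and a part with small norm. By (21) and Lemma 5, this splits $g_{[d]}$ into a bounded part and a part with small norm, uniformly in $\tau$.

So it suffices to bound the norm of
$$\varphi=g_{[d]}\,1\{|g_{[d]}|\le M,\ x<M\mathbf 1\}$$
for fixed $M$. Work on $B=(0,M\mathbf 1]$, with $\nu$ and $\sigma$ as in Lemma 5. Let $\mathsf K$ be the Markov kernel $y\mapsto(ye^a)\wedge M\mathbf 1$. If $\alpha,\alpha'\ll P^B$, then in total variation
$$\mathsf K(\alpha*\alpha')-\mathsf K\alpha*\mathsf K\alpha'\to0\qquad(\tau\to0).\tag{23}$$
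Indeed, the margins of $P^B$ have no atoms below $M$. So for almost every pair $(y,y')$ and each $j$, either $y_j\ne y_j'$ or both equal $M$. For small $\tau$, the independent perturbations cannot reverse any of these strict inequalities, and then $\mathsf K\delta_y*\mathsf K\delta_{y'}=\mathsf K\delta_{y\wedge y'}$. Dominated convergence gives (23).

Let $Q$ be the probability measure on $B$ with $\bar Q=\exp(\mathsf S_{[d]}\ell-\ell')$. Comparing survival functions gives
$$P'^B=e^{-|\nu|}e^{\mathsf K\nu}*Q,\qquad(g_{[d]}P')^B=\mathsf K\sigma*P'^B.$$
Apply (23) term by term in the exponential series. These two measures are then within $o(1)$ in total variation of
$$\tilde P=(\mathsf KP^B)*Q\qquad\text{and}\qquad\tilde G=(\mathsf K(gP)^B)*Q,$$
respectively. By (13), $\|\tilde G\|_{\tilde P}\le\|g\|$. Hence
$$\|\varphi\|^2=\int\varphi\,g_{[d]}\,dP'=\int\varphi\,d\tilde G+o(1)\le\|g\|\,\|\varphi\|+o(1).$$
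This proves (20), and the proposition. ∎

## 7. Proofs of Theorem 3 and Corollary 4

**The lower bound in Theorem 3.** We use the local asymptotic minimax theorem [20, Theorem 25.21]. It concerns a parameter in $\mathbb R^k$ that is pathwise differentiable along a linear space of scores, with efficient covariance $\Sigma$. For any estimators and any subconvex loss, the limiting worst-case risk along these paths at distance $n^{-1/2}$, with the supremum taken over finite sets of paths, is at least the expected loss of $N(0,\Sigma)$.

Consider the parameter $(\int A\,d\omega_i)_{i\le k}$. For the supremum norm, take the $\omega_i$ to be point masses in $\Delta_0$, and give $\mathbb R^k$ the maximum norm. For the $L^2$ norm, let their densities be the first $k$ elements of an orthonormal basis, and use the Euclidean norm. In both cases this finite-dimensional norm $|\cdot|$ of the error is at most its norm $\|\cdot\|_*$.

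Let $\Sigma$ be the covariance matrix of $(\int\mathbb A\,d\omega_i)_{i\le k}$. The corresponding matrices for the $\ell^{\gamma,\tau}$ are uniformly bounded. Apply Proposition 8 to the rational combinations of the $\omega_i$ and use a diagonal argument. This gives a sequence of parameters that satisfy (F), tend to $\ell$, and whose matrices tend to some $\Sigma'\ge\Sigma$.

For each $\varepsilon>0$, these parameters eventually lie in the open $\varepsilon$-neighbourhood of $\ell$. So do the paths through them, near their starting points. By the proof of Theorem 2(a), the minimax theorem applies at each of them. Passing to the limit and using Anderson's inequality, we get
$$\liminf_n\mathcal R_{n,\varepsilon}(T_n)\ge E\,\Phi(|N(0,\Sigma')|)\ge E\,\Phi(|N(0,\Sigma)|).$$
Let $k\to\infty$, along a dense sequence of points or along the basis. By monotone convergence the right side tends to $E\,\Phi(\|\mathbb A\|_*)$. Together with Section 3, this proves Theorem 3. ∎

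**Proof of Corollary 4.** Every $r^{-1}\psi_{rw}$ has projection $\psi_w^*$ on $\mathcal T$, and hence so does $\psi_w^\varpi$. This gives the inequality in (a), with equality only if $\psi_w^\varpi\in\mathcal T$. In that case
$$\langle\psi_w^\varpi,\psi_{rw}\rangle=r\|\psi_w^\varpi\|^2\qquad\text{for all }r>0.$$
On the other hand, (2) gives
$$|\langle\psi_{sw},\psi_{rw}\rangle|\le(d+1)^2\{e^{(s\wedge r)A(w)}-1\}.\tag{24}$$
For the CFG weight, (24) implies $\langle\psi_w^\varpi,\psi_{rw}\rangle=O(\log r)$ as $r\to\infty$. So equality forces $\psi_w^\varpi=0$.

At independence, with $t=s\wedge r$,
$$\langle\psi_{sw},\psi_{rw}\rangle=e^t-1-\sum_j(e^{tw_j}-1).$$
This is $O(t^2)$ as $t\to0$, and it is positive unless $w$ is a vertex. Hence $r^{-1}\psi_{rw}$ stays bounded and tends weakly to zero as $r\to0$. Its projection does not depend on $r$, so $\psi_w^*=0$. This is the nonparametric counterpart of the infinite Fisher information at independence observed by Tawn [19].

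Since $V_{\ell^n}(w)\le\|(1-R)\psi_w\|^2_{\ell^n}$, inequality (11) shows that $V_{\ell^n}(w)\to0$ when $\ell^n$ tends to independence. By (24) and dominated convergence, the Pickands and CFG variances tend to their values at independence, which are positive. ∎
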